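\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\def\A{\mathbb A}\def\PP{\mathbb P}\def\Gm{\mathbb G_m}
\def\cO{\mathcal O}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cJ{\mathcal J}\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\fE{\mathfrak E}\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fm{\mathfrak m}
\def\fp{\mathfrak p}\def\fr{\mathfrak r}\def\ft{\mathfrak t}
\let\wh\widehat \let\wt\widetilde \let\ov\overline
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\End}{End}
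\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{The topology of the arc space determines normal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can the singularities of a variety be recovered from the Zariski topological space of its arcs? We prove that they can, for normal varieties over an uncountable algebraically closed field of characteristic zero. Two such varieties with homeomorphic arc spaces have the same completed local rings, up to smooth factors and an automorphism of the ground field. It is enough to know the arc space near a constant arc to recover the singularity at its center. The result fails for seminormal varieties.
\end{abstract}

\maketitle

\section{Introduction}

It was Nash \cite{Nas95} who saw that the Zariski topology of the space of arcs carries information about singularities. Motivic integration \cite{DL99} and Musta\c t\u a's formula for log canonical thresholds \cite{Mus02} extract invariants of singularities from arcs. On a surface, the families of arcs through a singular point correspond to the exceptional curves of the minimal resolution \cite{FP12}. In this paper we show that the topological space of arcs remembers the singularity itself.

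Let $X$ be a variety over an uncountable algebraically closed field $k$ of characteristic zero. We write $X_\infty$ for its arc space and $\iota(x)$ for the constant arc at a closed point $x$. The local isomorphism problem, posed by Hauser and studied by de Fernex, Ein and Ishii \cite{dFEI18} and by Mallory \cite{Mal18}, starts from a morphism of germs that induces isomorphisms on the schemes of local jets, and asks whether this morphism is an isomorphism. Suppose instead that we are given no morphism, no scheme structure, and no projection to $X$ or to its jet schemes, but only a homeomorphism
\[
X_\infty\approx Y_\infty .
\]
Must $X$ and $Y$ have the same singularities? We call this the \emph{topological isomorphism problem}.

We solve it affirmatively for all normal varieties. If a neighborhood of $\iota(x)$ is homeomorphic to a neighborhood of $\iota(y)$ by a map matching these two points, then, after conjugating $Y$ by an automorphism of $k$, we have
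\[
\wh\cO_{X,x}[[u_1,\dots,u_a]]\cong\wh\cO_{Y,y}[[v_1,\dots,v_b]]
\]
for some $a$ and $b$. For an isolated singularity one can take $a=b=0$ (Theorem~\ref{th:local}). If the whole arc spaces are homeomorphic, then no condition on base points is needed, and every singularity of one variety occurs in this sense on the other (Theorem~\ref{th:global}). The extra variables, the field automorphism and the normality hypothesis are all necessary.

The proof has two parts. We first show that a homeomorphism of arc spaces is algebraic on every family of arcs with normal base. This is an analogue of the reconstruction theorems for varieties due to Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS23} and to Castle and O'Gorman \cite{CO26}. It does not yet give an isomorphism of germs, since the homeomorphism need not respect the origins of arcs or the parameter $t$.

In the second part we transport the rescaling $t\mapsto\lambda t$ from $Y_\infty$ to $X_\infty$. This gives a family of endomorphisms of $(X,x)$ which is the identity for $\lambda=1$ and factors through $Y$ for $\lambda=0$. If the family degenerates, then a summand of the tangent sheaf of $X$ carries a connection which is regular along all arcs. Using a torus action and the positivity of Chern classes, we show that such a degeneration can only take place along a smooth factor.

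\section{The topological isomorphism problem}

The field $k$ is as above. Varieties are integral and quasi-projective over $k$, and $X$, $Y$ denote varieties of positive dimension. A \emph{conjugate} of $Y$ is the same scheme with its $k$-structure changed by an automorphism of $k$.

We denote by $\psi_m\colon X_\infty\to X_m$ and $\pi\colon X_\infty\to X$ the projections, and by $\iota\colon X\to X_\infty$ the section of constant arcs. If $X=\Spec R$, then an $A$-valued arc is a homomorphism $R\to A[[t]]$. An $A[[s]]$-valued arc $w(s,t)$ is called a \emph{wedge}, and $w(0,t)$ is its \emph{special arc}.

We use the following standard facts (see \cite{EM09}). The space $X_\infty$ is irreducible. Its formation commutes with \'etale base change. If $U$ is smooth and affine with \'etale coordinates, then $U_\infty\cong U\times\A^\infty$, where $\A^\infty=\Spec k[z_1,z_2,\dots]$. Since $k$ is uncountable, the spectrum of a countably generated $k$-algebra is Jacobson, and its closed points are its $k$-points.

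Let $\Theta_X$ be the sheaf of derivations of $\cO_X$, and let $\Theta_X(x)\subset T_xX$ be the space of their values at a closed point $x$. If this space has dimension $m$, then by a lemma of Zariski
\begin{equation}\label{eq:model}
\wh\cO_{X,x}\cong R_0[[u_1,\dots,u_m]],
\end{equation}
where all derivations of $R_0$ vanish at the closed point. The ring $R_0$ is unique up to isomorphism, and is the completed local ring of a transversal slice of $X$ (see \cite{CH22,CH23}).

\begin{defi}
The ring $R_0$ is the \emph{minimal formal model} of $(X,x)$. If $m=0$, we say that $(X,x)$ has \emph{no smooth factor}.
\end{defi}

For instance, an isolated singular point has no smooth factor.

Ishii and Winkelmann \cite{IW10} proved that an isomorphism $X_\infty\cong Y_\infty$ commuting with the rescaling of $t$ induces an isomorphism $X\cong Y$. They also found non-isomorphic smooth affine surfaces with isomorphic arc spaces. Chiu and Hauser \cite{CH23} proved that the formal neighborhood of $\iota(x)$ detects whether $(X,x)$ has a smooth factor. Since $(\A^1)_\infty\cong(\A^2)_\infty$, the dimension of that factor cannot be recovered. Nor can the topology distinguish a variety from its conjugates. This leads to the following formulation.

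\begin{problem}[Topological Isomorphism Problem]\label{pr:top}
If $X_\infty$ and $Y_\infty$ are homeomorphic, do $X$ and a conjugate of $Y$ have the same minimal formal models?
\end{problem}

The answer is negative without normality, even for isolated seminormal singularities.

\begin{eg}
Let $X$ be obtained from $\A^n$ by identifying two points. \'Etale locally on $X$, the normalization is a disjoint union of closed immersions. Hence $(\A^n)_\infty\to X_\infty$ is a closed surjection, and it identifies only two constant arcs. Thus $X_\infty$ is homeomorphic to $\A^\infty$ with two closed points identified, whatever the value of $n$.
\end{eg}

\section{Homeomorphisms of arc spaces}

A homeomorphism cannot see nilpotents or cusps, so we need a weaker notion of morphism.

\begin{defi}
A \emph{test ring} is a $k$-algebra which is a normal Noetherian domain. A \emph{weak morphism} of $k$-schemes is a natural transformation between their functors of points restricted to test rings. A \emph{weakly regular function} is a weak morphism to $\A^1$.

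A \emph{chart} is a scheme $\cS=S\times\A^\infty$, where $S$ is a smooth affine variety. Its \emph{levels} are the varieties $S_n=S\times\A^n$.
\end{defi}

If $A$ is a test ring, then so is $A[[s]]$. Every constructible subset of a chart is pulled back from some level, and so is every prime divisor. A nonempty principal open subset of a chart is again a chart.

\begin{lem}\label{l:factor}
Let $\cU\subset X_\infty$ be open, and let $A\supset k$ be a field or a discrete valuation ring. Then every morphism $\Spec A\to\cU$ factors through a chart.
\end{lem}

\begin{proof}
We may assume that $X=\Spec R$. The map $k[t]\to A[[t]]$ is regular. By Popescu's theorem \cite{Pop86}, the map $R[t]\to A[[t]]$ therefore factors through a smooth $k[t]$-algebra $C$. We may take $C$ \'etale over a polynomial ring in at least one variable over $k[t]$. The functor $A'\mapsto\Hom_{k[t]}(C,A'[[t]])$ is then represented by $\Spec(C/tC)\times\A^\infty$, and a suitable principal open subset of this scheme is the required chart.
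\end{proof}

\begin{lem}\label{l:weak}
\begin{enumerate}
\item A weakly regular function on a chart is regular.
\item A weakly regular function on $X_\infty$ that vanishes at the generic point is zero.
\end{enumerate}
\end{lem}

\begin{proof}
A weakly regular function $b$ is determined by its values on fields.

(1) The ring $\cO(\cS)$ is a Krull domain, and its localizations at primes of height one are test rings. So the value $b'$ of $b$ at the generic point lies in $\cO(\cS)$. Given a point with values in a field $K$, add to each of its \'etale coordinates the product of $s$ with a new indeterminate. We obtain a $K'[[s]]$-point that deforms the given point to the generic point of $\cS$. Hence $b=b'$ everywhere.

(2) By (1), $b$ vanishes on $\wt X_\infty$ for a resolution $\wt X\to X$. For each closed subvariety $W\subset X$, the generic point of $W_\infty$ lifts to $\wt X_\infty$. By (1) again, $b$ vanishes on $\wt W_\infty$ for a resolution $\wt W\to W$. Every arc lifts to some $\wt W$.
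\end{proof}

\begin{thm}\label{th:alg}
Let $\Phi\colon\cU\to\cV$ be a homeomorphism between nonempty open subsets of $X_\infty$ and $Y_\infty$. After replacing $Y$ by a conjugate, $\Phi$ is induced by a weak isomorphism.
\end{thm}

We say that a map $F$ from an integral scheme to $Y_\infty$ is \emph{generically algebraic} if each $\psi_m\circ F$ agrees with a morphism on the closed points of a dense open set. The theorem will follow from the next two lemmas. The use of pencils comes from \cite{KLOS23}, and the passage through definability parallels \cite{CO26}. Both works also contain statements in the spirit of the second lemma. Here the infinite supply of coordinates makes the argument short.

\begin{lem}\label{l:generic}
After replacing $Y$ by a conjugate, $\Phi$ and $\Phi^{-1}$ are generically algebraic.
\end{lem}

\begin{proof}
Choose an open chart $\cS\subset\cU$ whose image lies in an open chart of $Y_\infty$. The image is quasi-compact, so $\Phi(\cS)=V\times\A^\infty$ for a smooth variety $V$. Call $z\in\cO(\cS)$ a \emph{coordinate} if $z=z_j+f$ with $f\in\cO(S_{j-1})$. For such $z$, the sets $D_c=\Phi(\{z=c\})$, $c\in k$, are disjoint prime divisors that cover the closed points of $\Phi(\cS)$. We claim that they are the fibers of a constructible map defined at a finite level.

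After raising the level of $V$, infinitely many $D_c$ come from divisors on $V$ having the same Hilbert polynomial in a projective compactification. So there is a locally closed subvariety $H$ of the Hilbert scheme, of dimension $h\ge1$, which parametrizes prime divisors of $V$ and in which the $D_c$ are dense. Let $I\subset V\times H$ be the incidence variety, and let $n=\dim V$. The map $I\to V$ is dominant. If it is not birational, then the complement of the diagonal in $I\times_VI$ has dimension at least $n+2h-2$. Its fibers over $H\times H$ are intersections of distinct prime divisors, and have dimension at most $n-2$. It therefore dominates $H\times H$, which is impossible because the $D_c$ are disjoint.

Thus $I\to V$ is birational, $H$ is a curve, and we have a morphism $q\colon V^0\to H$ on a dense open set. If $D_c$ meets $V^0\times\A^\infty$, then it is contracted by $q$, because it misses infinitely many fibers. It is then the pull-back of a member of $I$. Only finitely many $D_c$ remain, and the claim follows.

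We can now write $z=\theta_z\circ q_z\circ\Phi$, where $q_z$ is a constructible map onto a constructible set $C_z$ and $\theta_z\colon C_z\to k$ is a bijection. The homeomorphism $\Phi$ preserves constructible subsets. Applying this to $\{z=z_1\}$, for $z=z_j+f$ with $j>1$, we see that $\theta_{z_1}^{-1}\theta_z$ has constructible graph. Applying it to $\{z_1+z_2=z_3\}$ and $\{z_1z_2=z_3\}$, we see that the field operations transported to $C_{z_1}$ are constructible.

By a theorem of Poizat \cite[Theorem 4.15]{Poi01}, an infinite field definable in $k$ is definably isomorphic to $k$. So $\theta_{z_1}$ is a constructible map followed by an automorphism of $k$. We use this automorphism to conjugate $Y$. Then $z\circ\Phi^{-1}$ is constructible for each of the coordinates above. Every $f\in\cO(\cS)$ is a difference of two of them, so $\Phi^{-1}$ is generically algebraic.

By symmetry, there is $\sigma\in\Aut(k)$ such that $\sigma\circ g\circ\Phi$ is generically a rational function for every rational function $g$ on $\cV$. Taking $g=z_1\circ\Phi^{-1}$, we find that $\sigma$ agrees with a rational function off a finite set. Since $\sigma$ fixes the integers, it is the identity.
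\end{proof}

\begin{lem}\label{l:regular}
Let $F\colon\cS\to Y_\infty$ be a continuous, generically algebraic map from a chart, taking closed points to closed points. If the closure of its image has dimension at least two, then $F$ is induced by a morphism.
\end{lem}

\begin{proof}
For $m\gg0$, a projective closure $W$ of $\psi_mF(\cS)$ has dimension at least two. The map $\psi_mF$ is generically given by a dominant rational map $f\colon S_n\dashrightarrow W$. Let $\Gamma\subset S_n\times W$ be the closure of its graph. Fix the values of the $z_j$ with $j>n$, and let $F'\colon S_n\to W$ be the resulting restriction of $\psi_mF$. It suffices to show that $b=F'(a)$ for every closed point $(a,b)\in\Gamma$. Indeed, $f$ is then a morphism by Zariski's main theorem, and is equal to every such $F'$.

Suppose that $b\ne F'(a)$, and let $E$ be a prime divisor over $\Gamma$ with center $(a,b)$. The restriction of $\operatorname{ord}_E$ to $k(W)$ has residue field of transcendence degree at least $\dim W-1\ge1$. So some $g\in k(W)$ restricts to a nonconstant function on $E$. Write $g=g_1/g_2$ on an affine open set containing $b$ and $F'(a)$. Adding to $g_2$ a high power of a function that vanishes at $b$ but not at $F'(a)$, if necessary, we may assume that $g$ is regular at $F'(a)$.

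For general $c$, the closure of $\{g\circ f=c\}$, taken from the open set where $f=F'$, meets $E$. Its closure in $S_n$ therefore contains $a$. By continuity $g(F'(a))=c$ for all general $c$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alg}]
All maps to $X_\infty$ are tacitly restricted to the inverse image of $\cU$. By the two lemmas, $\Phi$ induces a morphism on $\wt X_\infty$. Let $W\subset X$ be a closed subvariety of positive dimension. Choose a smooth locally closed subvariety $W'\subset\wt X$ which is \'etale over $W$. The map $W'_\infty\to W_\infty$ is \'etale and $\Phi$ induces a morphism on $W'_\infty$, so $\Phi$ is generically algebraic on $W_\infty$. By Lemma~\ref{l:regular}, it induces a morphism on $\wt W_\infty$.

We next show that $\Phi\circ u$ is a morphism for every nonconstant morphism $u\colon\cS\to\cU$ from a chart. Let $W$ be the smallest closed subvariety such that $u(\cS)\subset W_\infty$, and write $\wt W$ as the blow-up of an ideal. On a dense open subset of $\cS$ the arcs have constant order along this ideal, and there $u$ lifts to $\wt W_\infty$. So $\Phi\circ u$ is generically algebraic, and Lemma~\ref{l:regular} applies whenever some $\psi_mu$ has image of dimension at least two. In general, $u$ factors through a family with this property. If some arc $\gamma$ of $u$ is nonconstant, we use the family $\gamma(c_1t+c_2t^2)$ over $\cS\times\A^2$. Otherwise $u$ comes from a morphism $S_n\to X$, and we use $(S_n)_\infty\to X_\infty$.

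Lemma~\ref{l:factor} now defines $\Phi$ on points with values in fields and discrete valuation rings. The result does not depend on the factorization. Indeed, for two charts, the two morphisms to $\cV$ agree on the closed points of the fiber product over $\cU$, and hence on its reduction.

Let $A$ be a test ring with fraction field $K$, and let $\gamma\in\cU(A)$. After localizing $A$, the continuous map $\Phi\circ\gamma$ lands in an affine open set. The coordinates of $\Phi(\gamma_K)$ lie in $A_\fp$ for all $\fp$ of height one, and hence in $A$. This defines $\Phi(\gamma)$. It has the correct value at any prime $\fp$, as one sees by choosing a discrete valuation ring of $K$ dominating $A_\fp$. Thus $\Phi$ is a weak morphism, and so is $\Phi^{-1}$. They are mutually inverse by Lemmas~\ref{l:factor} and~\ref{l:weak}(1).
\end{proof}

\section{Vector fields on arc spaces}\label{s:fields}

Throughout this section, $X=\Spec R$ is a normal affine variety and $\Theta=\Der_k(R)$. Let $\cB$ be the ring of weakly regular functions on $X_\infty$. By Lemma~\ref{l:weak}, it is a subring of $\cO((X_{\rm reg})_\infty)$. In particular, a derivation of $\cB$ is determined by its values on the image of $\cO(X_\infty)$.

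Expanding $b(\gamma(st))$ in powers of $s$ gives a grading $\cB=\bigoplus_{j\ge0}\cB_j$, with
\begin{equation}\label{eq:homog}
b(\gamma(ct))=c^jb(\gamma)\qquad\text{for } b\in\cB_j,\ \gamma\in X_\infty(A),\ c\in A.
\end{equation}
Similarly, we have $b(\gamma(t+s))=(e^{s\partial}b)(\gamma)$ for a derivation $\partial$ of $\cB$ of degree one.

\begin{defi}
Let $\fE=\bigoplus_{j\ge0}\fE_j$ be the graded Lie algebra of $k$-derivations of $\cB$ that commute with $\partial$.
\end{defi}

An element $\xi\in\fE$ is determined by its restriction $R\to\cB$. We view it as a rule that assigns to an arc $\gamma$ a tangent vector $\xi(\gamma)$ at $\gamma(0)$. The next lemma says that a rule belongs to $\fE$ exactly when $\xi(\gamma)$ is the initial velocity of an arc that starts at $\gamma(0)$ and depends naturally on $\gamma$.

\begin{lem}\label{l:flow}
Every $\xi\in\fE$ is the coefficient of $s$ in a homomorphism $R\to\cB[[s]]$ that reduces to the inclusion modulo $s$. Conversely, if a homomorphism $F\colon R\to\cB[[z,s]]$ reduces to the inclusion modulo $s$, then the coefficient of each $sz^i$ belongs to $\fE$.
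\end{lem}

\begin{proof}
For the first assertion, take $e^{s\xi}$. For the second, $e^{t\partial}F$ defines a natural map $X_\infty(A)\to X_\infty(A[[z,s]])$. Pulling back functions gives a homomorphism $\cB\to\cB[[z,s]]$ that extends $F$. Its coefficient of $sz^i$ is a derivation of $\cB$. This derivation commutes with $\partial$ on $\cO(X_\infty)$, and hence on $\cB$.
\end{proof}

It follows that $\fE_0=\Theta$. Substituting $bs$ for $s$, we see that $\fE$ is a $\cB$-submodule of $\Der_k(R,\cB)$. We also obtain the following \emph{substitution rule}: if $\xi\in\fE$ and $\gamma\mapsto F(\gamma)$ is a natural map of arcs with $F(\gamma)(0)=\gamma(0)$, then $\gamma\mapsto\xi(F(\gamma))$ belongs to $\fE$.

In \'etale coordinates on $X_{\rm reg}$, the elements of $\fE_1$ and $\fE_2$ have the forms
\[
\xi(\gamma)=M\dot\gamma\qquad\text{and}\qquad\xi(\gamma)=M\ddot\gamma+\Gamma(\dot\gamma,\dot\gamma),
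\]
where derivatives are taken at $t=0$ and $\Gamma$ is symmetric. In both cases $M$ is an endomorphism of the tangent bundle of $X_{\rm reg}$, and hence of $\Theta$ by normality.

\begin{defi}
We call $M$ the \emph{symbol} of $\xi$. Let $\cN$ and $\cJ$ be the $R$-modules of symbols of elements of $\fE_1$ and $\fE_2$, respectively.
\end{defi}

\begin{prop}\label{p:NJ}
The module $\cN$ is a subalgebra of $\End_R(\Theta)$, and $\cN\fE\subset\fE$. The module $\cJ$ is a two-sided ideal of $\cN$, and $\cN/\cJ$ is commutative. Both modules are stable under the Lie derivatives $\mathcal L_\eta$ for $\eta\in\Theta$.
\end{prop}

\begin{proof}
Substituting into $M\dot\gamma$ a natural arc with velocity $\xi'(\gamma)$ gives $M\xi'\in\fE$. Hence $\cN\cN\subset\cN$ and $\cN\cJ\subset\cJ$. Substituting $\gamma(t^2)$ into an element of $\fE_2$ gives $\cJ\subset\cN$. The bracket of $M\dot\gamma$ and $M'\dot\gamma$ lies in $\fE_2$ and has symbol $M'M-MM'$, so $\cJ$ contains all commutators. Finally, $[\eta,\xi]$ has symbol $\mathcal L_\eta M$.
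\end{proof}

An element $\xi\in\fE_2$ defines an operator on vector fields on $X_{\rm reg}$ by the formula $D_vw=M\,v(w)+\Gamma(v,w)$, where $v(w)$ is the coordinatewise derivative. This is independent of the coordinates, is linear in $v$, and satisfies
\begin{equation}\label{eq:leibniz}
D_v(gw)=gD_vw+v(g)Mw.
\end{equation}
Like a connection, $D$ can be pulled back along morphisms. Although it is only defined on the smooth locus, it has the following regularity properties.

\begin{lem}\label{l:lattice}
\begin{enumerate}
\item Let $R\subset A$ be an inclusion in a test ring. Let $\cT_A\subset\Der_k(R,A)$ be the $A$-module spanned by the velocities of the arcs $R\to A[[t]]$ lifting this inclusion. Then $\cT_A$ is stable under $\cN$, and under $D_v$ for all $v\in\Der_k(A)$.
\item The derivative $D_\partial$ along the arc maps $\fE_j$ to $\fE_{j+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
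Let $w$ be the velocity of an arc $\gamma_1$ as in (1). By Lemma~\ref{l:flow}, every element of $\fE$ takes such an arc into $\cT_A$. In particular $\cN w\subset\cT_A$. Let $\gamma_2$ be the arc $e^{tv}|_R$, and let $\gamma_3=e^{tv}\circ\gamma_1$, where $v$ acts on coefficients. Then $\dot\gamma_3=\dot\gamma_1+\dot\gamma_2$ and $\ddot\gamma_3=\ddot\gamma_1+\ddot\gamma_2+2v(w)$, so
\[
2D_vw=\xi(\gamma_3)-\xi(\gamma_1)-\xi(\gamma_2).
\]
Together with \eqref{eq:leibniz}, this proves (1). For (2), use the same identity with $\cB$ in place of $A$ and $v=\partial$, and apply the substitution rule.
\end{proof}

\section{Connections and torus actions}\label{s:torus}

We keep the notation of Section~\ref{s:fields} and fix a closed point $x\in X$. Let $(\wh R,\fm)$ be the completed local ring, written as in \eqref{eq:model}. A hat on an $R$-module denotes its tensor product with $\wh R$. Let $V\subset\fm/\fm^2$ be the annihilator of $\Theta_X(x)$. It is the cotangent space of $R_0$.

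Let $G$ be the identity component of the pro-algebraic group $\Aut_k(\wh R)$. It is an extension of its image $\ov G\subset GL(\fm/\fm^2)$ by a pro-unipotent group. Its Lie algebra $\fg\subset\wh\Theta$ consists of the vector fields vanishing at $x$. Choose a maximal torus $T_0$ of $\Aut_k(R_0)$. Its product $T$ with the diagonal torus of the variables $u_i$ is a maximal torus of $G$.

The centralizer $H$ of $T$ is the product of $T$ and a pro-unipotent group. Since $T$ has no nonzero invariants in $\Theta_X(x)$, the Lie algebra of $H$ is $\fh=\wh\Theta^T$. We denote the projection $\fh\to\ft$ by $\eta\mapsto\eta_s$, and use it to view characters of $T$ as linear forms on $\fh$. By continuity, the finite modules $\wh\cN$, $\wh\cJ$ and $\wh\fE_2$ are stable under $\fg$, and hence under $T$.

\begin{lem}\label{l:vanish}
If $\eta\in\wh\Theta$ vanishes at a prime $\fp\subset\wh R$, then so does $M\eta$ for every $M\in\wh\cN$.
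\end{lem}

\begin{proof}
We may assume that $M$ is the symbol of some $\xi\in\fE_1$. Then $M\eta$ is the value of $\xi$ on the $\wh R$-valued arc $e^{t\eta}$. This arc becomes constant over the residue field of $\fp$, and $\xi$ vanishes on constant arcs by \eqref{eq:homog}.
\end{proof}

\begin{defi}
A cocharacter of $T$ is \emph{attracting} if its weights on $\fm/\fm^2$ are nonnegative. Let $\Sigma$ be the set of weights $\beta$ of $T$ on $V$ with the following two properties: $\beta$ is positive on some attracting cocharacter, and the kernel of $\beta$ on $\fh$ is the set of elements vanishing at some fixed prime of $\wh R$.
\end{defi}

The set $\Sigma$ is invariant under the Weyl group. So a positive multiple of $\sum_{\beta\in\Sigma}\beta$ extends to a character $\delta\colon\ov G\to\Gm$. Let $\tau\colon\fg\to k$ be its differential. Note that $\delta$ is defined in terms of $\wh R$ alone.

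An attracting cocharacter gives a weight decomposition $\wh R=\prod_{n\ge0}Q_n$. The ring $Q=\bigoplus Q_n$ is finitely generated over the complete local ring $(Q_0,\fm_0)$, and its completion at $x$ is $\wh R$.

\begin{lem}\label{l:delta}
If $\nu$ is attracting and acts nontrivially on $V$, then $\langle\delta,\nu\rangle>0$.
\end{lem}

\begin{proof}
We may replace $\nu$ by its component in $T_0$. The group $H$ acts on the nonempty projective scheme $\Proj(Q/\fm_0Q)$ through a connected solvable algebraic group. By Borel's fixed point theorem, $Q/\fm_0Q$ has an $H$-equivariant graded quotient which is a domain of dimension one. Its graded pieces have dimension at most one, so each $\eta\in\fh$ acts on it as a multiple of the Euler derivation. Some $T$-homogeneous coordinate of positive $\nu$-weight survives in this quotient. Its weight $\beta$ belongs to $\Sigma$ and is positive on $\nu$. All other elements of $\Sigma$ are nonnegative on $\nu$.
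\end{proof}

The main result of this section is the following.

\begin{prop}\label{p:tau}
If $M\in\cN$ is nilpotent modulo $\cJ$, then $\tau(M\eta)=0$ for all $\eta\in\fg$.
\end{prop}

It is a consequence of the next lemma, which contains the geometric part of the argument.

\begin{lem}\label{l:key}
Let $\chi$ be a primitive cocharacter of $T_0$ spanning an extremal ray of the cone of attracting cocharacters, and let $\epsilon\in\ft$ be its generator. If $\Pi\in\wh\cJ^T$ is idempotent, then $(\Pi\epsilon)_s=0$.
\end{lem}

\begin{proof}
Put $\zeta=\Pi\epsilon$ and suppose that $\zeta_s\neq0$. We will construct a vector field of $\chi$-weight $-1$ that does not vanish at $x$. This is a contradiction, since $\chi$ acts trivially on $\Theta_X(x)$.

Let $Q$ be the graded ring of $\chi$, and set
\[
W=\Spec Q,\qquad Z=\Spec Q_0\subset W,\qquad W^\circ=W\setminus Z,\qquad E=\Proj Q.
\]
Every nonempty closed $\Gm$-invariant subset of $W$ contains $x$. In particular $W$ is normal, and so is $Z$. Derivations and differentials on $W$ are understood to be continuous on $Q_0$. We identify equivariant finite $\wh R$-modules with graded $Q$-modules.

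Choose a $T$-invariant element of $\wh\fE_2$ with symbol $\Pi$, and let $D$ be its operator. By \eqref{eq:leibniz}, $\nabla=\Pi D$ is an invariant connection on the summand $\Theta'=\Pi\,\Theta_W$ over $W_{\rm reg}$.

\smallskip
\emph{Step 1: the connection extends to a resolution.}
Let $\mu\colon\wt W\to W$ be a $\Gm$-equivariant projective resolution which is an isomorphism over $W_{\rm reg}$ \cite{Tem12}. Let $\cE$ be the smallest $\cO_{\wt W}$-module of rational sections of $\Theta'$ that contains $\Pi\,\Theta_{\wt W}$ and is stable under $\nabla_v$ for all $v\in\Theta_{\wt W}$. It is an increasing union of equivariant coherent sheaves. We claim that
\begin{equation}\label{eq:bounded}
\cE\subset\mathcal Hom(\mu^*\Omega_W,\cO_{\wt W}).
\end{equation}
By equivariance and properness, it suffices to check this over the completed local ring $A$ at a closed point of $\mu^{-1}(x)$. There the right side is $\Der_k(R,A)$. The module $\cT_A$ contains each $v\in\Theta_{\wt W}$, as the velocity of $e^{tv}$, and so it contains $\cE$ by Lemma~\ref{l:lattice}(1). This proves the claim. Thus $\cE$ is coherent. Since it carries a connection, it is locally free.

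\smallskip
\emph{Step 2: the weights of the connection.}
The operator $\alpha=\nabla_\epsilon-\mathcal L_\epsilon$ is a $T$-invariant linear endomorphism of $\Theta'$, and it preserves $\cE$. Let $K$ be the function field of $W$, and let $o\colon\A^1_K\to\wt W$ be the generic orbit, given by $f\mapsto t^nf$ on $Q_n$. Using the action, we identify $o^*\cE$ with a graded $K[t]$-lattice in $\Theta'_K[t,t^{-1}]$. This lattice is stable under $\nabla_t=\partial_t+\alpha/t$.

The operator $\nabla_t$ lowers degrees, so it is locally nilpotent on the lattice. The lattice therefore has a basis of homogeneous horizontal sections. These have the form $t^{-a}w$, with $a\in\mathbb Z$ and $\alpha w=aw$. Hence $\alpha$ is diagonalizable with integer eigenvalues, and we have eigenspace decompositions $\Theta'=\bigoplus\Theta_a$ and $\cE=\bigoplus\cE_a$. Each summand inherits a connection by projection. By \eqref{eq:bounded},
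\begin{equation}\label{eq:kill}
w(Q_n)=0\qquad\text{for } w\in\Theta_a \text{ and } n<a.
\end{equation}

Write $\zeta=\sum\zeta_a$. The velocity of $o$ is $t^{-1}\epsilon$, so $t^{-1}\zeta\in o^*\cE$, and only positive $a$ occur in this sum. Each $\zeta_a$ lies in $\fh$, and it kills $Q_0$ by \eqref{eq:kill}. Since $\chi$ is extremal, the weights of $\fm/\fm^2$ that vanish on $\chi$ span $\chi^\perp$. Therefore $(\zeta_a)_s$ is a multiple of $\epsilon$.

From now on, fix $a>0$ for which this multiple is nonzero, and let $r$ be the rank of $\Theta_a$. The derivation $\zeta_a$ is bijective on $Q_n$ for all $n>0$. So it has no zeros on $W^\circ$.

\smallskip
\emph{Step 3: the sheaf $L=\cO_E(a)$ is an ample line bundle.}
Let $p\in W^\circ$ be a $k$-point over $x\in Z$, and let $e$ be the order of its stabilizer. It suffices to show that $e$ divides $a$. Here we must use arcs that may lie in the singular locus.

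By Proposition~\ref{p:NJ} and Lemma~\ref{l:lattice}(2), we have $\xi_j:=\nabla_\partial^{\,j}(\Pi\dot\gamma)\in\wh\fE_{j+1}$. Fix $f\in Q_n$ and put $b=\xi_j(f)\in\wh R\otimes\cB_{j+1}$. We evaluate $b$ on the $\wh R$-valued arc $\gamma=\chi((1+t)^{1/e})$. Its velocity at time $t$ is $\epsilon/(e(1+t))$. Since $\nabla_\epsilon\zeta_{a'}=a'\zeta_{a'}$, we obtain
\[
b(\gamma)=\frac1e\sum_{a'>0}\ \prod_{i=1}^j\Big(\frac{a'}e-i\Big)\,\zeta_{a'}(f)\ \in Q_n.
\]

Let $c\colon\wh R\to k[[y]]$ send $g\in Q_l$ to $g(p)y^{l/e}$. The arc $c\circ\gamma$ is $g\mapsto g(p)(y+yt)^{l/e}$. It is obtained from the arc $g\mapsto g(p)(y+t)^{l/e}$ by substituting $yt$ for $t$. By \eqref{eq:homog}, $c(b(\gamma))$ is divisible by $y^{j+1}$. As it is a constant multiple of $y^{n/e}$, it vanishes for large $j$. In other words,
\[
\sum_{a'>0}\ \prod_{i=1}^j\Big(\frac{a'}e-i\Big)\,\zeta_{a'}(f)(p)=0\qquad\text{for } j\gg0.
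\]
If $e\mid a'$, the product is zero for large $j$. Otherwise it is asymptotic to a nonzero multiple of $(-1)^jj!\,j^{-a'/e}$, so the remaining sequences are linearly independent. If $e\nmid a$, it follows that $\zeta_a(f)(p)=0$ for every $f$. This contradicts Step~2.

\smallskip
\emph{Step 4: the fibers of $E\to Z$ have pure dimension $r-1$.}
Let $F$ be a smooth projective variety, $P\to F$ a $\Gm$-torsor, and $P\to\mu^{-1}(W^\circ)$ an equivariant morphism. The sections of weight $-a$ of $\cE_a|_P$ form a vector bundle $\cF$ of rank $r$ on $F$. These sections are killed by $\nabla_\epsilon$, so the connection descends to $\cF$. Hence the Chern classes of $\cF$ are numerically trivial \cite{Ati57}. The sections of weight zero form the bundle $\cF\otimes L$, which has the nowhere vanishing section $\zeta_a$. Therefore
\[
c_1(L|_F)^r\equiv c_r(\cF\otimes L)=0.
\]

The Deligne--Mumford stack $[\mu^{-1}(W^\circ)/\Gm]$ is proper and surjective over $E$. So every subvariety of the closed fiber of $E\to Z$ has a generically finite cover by such an $F$. Since $L$ is ample, the closed fiber has dimension at most $r-1$. On the other hand, $\Theta_a\subset\Theta_{W/Z}$ by \eqref{eq:kill}, so the generic fiber has dimension at least $r-1$. This proves the assertion, and it also shows that $\Theta_a=\Theta_{W/Z}$.

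\smallskip
\emph{Step 5: $a=1$, and the generic fiber of $W\to Z$ is $\A^r$ with the standard action.}
We denote geometric generic fibers by a bar. They are normal varieties. If $r=1$, then $\ov W=\A^1$ with weight one because $\chi$ is primitive, and $a=1$ by \eqref{eq:kill}.

Suppose that $r\ge2$. The quotient $\ov W{}^\circ/\mu_a$ is the $\Gm$-torsor of $L$ over $\ov E$. Let $C\subset\ov E$ be a general complete intersection curve. It avoids the singularities of $\ov E$ and the image of those of $\ov W{}^\circ$. As in Step~4, on a finite cover of $C$ the invariant sections of $\det\Theta_{\ov W}$ form a line bundle numerically equivalent to $rL$. The Jacobian of $\ov W{}^\circ\to\ov W{}^\circ/\mu_a$ maps this line bundle to $\cO(-K_{\ov E})$. Hence
\begin{equation}\label{eq:degree}
(K_{\ov E}+rL)\cdot C\le0,
\end{equation}
and equality holds only if the quotient map is unramified in codimension one.

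We now use an argument of Fujita \cite{Fuj89}. Let $E'\to\ov E$ be a resolution. By \eqref{eq:degree}, $h^0(K_{E'}+jL)$ is zero for $j<r$ and at most one for $j=r$. By Kawamata--Viehweg vanishing, it is a polynomial in $j\ge1$, and so it equals $(L^{r-1})\binom{j-1}{r-1}$. Taking $j=r$ gives $(L^{r-1})=1$ and $K_{\ov E}+rL\sim0$. Taking $j=r+1$ then gives $h^0(\ov E,L)\ge r$.

A polarized variety of dimension $r-1$ and degree one with at least $r$ sections is $(\PP^{r-1},\cO(1))$ \cite[Theorem 1.1]{KO73}. Thus equality holds in \eqref{eq:degree}. By purity, $\ov W{}^\circ\to\A^r\setminus\{0\}$ is a connected \'etale cover of degree $a$. So $a=1$ and $\ov W=\A^r$. A basis of the degree one part gives the same description of the generic fiber itself.

\smallskip
\emph{Step 6: construction of the vector field.}
We begin with a degree count, as in \cite[Lemma 2.12]{Fuj87}. Choose $r$ elements of some $Q_N$ with no common zero on $E$. They define a finite morphism $q\colon E\to\PP_Z^{r-1}$, which has degree $N^{r-1}$ by Step~5. Each reduced component of a geometric fiber of $E\to Z$ maps onto $\PP^{r-1}$ with degree at least $N^{r-1}$, because $L$ is a line bundle. Since $\PP_Z^{r-1}$ is normal, a geometric point has at most $N^{r-1}$ preimages under $q$, and $q$ is \'etale over it if equality holds \cite[18.10.16]{EGA}. So every fiber of $W^\circ\to Z$ is irreducible, and this morphism is smooth at the generic point of every fiber. By Hensel's lemma, it has a section $\sigma$ contained in its smooth locus.

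The generic fiber of $W\to Z$ is a vector space. Let $\theta$ be the constant vector field on it defined by the vector $\sigma$. It has weight $-1$, and it agrees with $\epsilon$ at the point $\sigma$. It is horizontal along the fiber for the connection on $\Theta_a$. Indeed, its derivative in a constant direction has weight $-2$, and there are no nonzero vector fields of that weight on $\A^r$.

We claim that $\theta$ is regular on $W$. By Step~4, a polar divisor would be the fiber over a point of codimension one of $Z$. Let $\varpi$ be a uniformizer at this point, and let $l>0$ be the order of the pole. Then $\varpi^l\theta$ restricts to a nonzero horizontal section on the smooth locus of the fiber, which is connected. So it has no zeros there. But along $\sigma$ it equals $\varpi^l\epsilon$, which vanishes on that fiber. This proves the claim.

Thus $\theta$ is a locally nilpotent derivation of $Q$, and $\exp(\theta)$ carries the zero section to $\sigma$. Since $\sigma(x)\ne x$, the vector field $\theta$ does not vanish at $x$.
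\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tau}]
Let $\beta\in\Sigma$. By Lemma~\ref{l:vanish}, the kernel of $\beta$ is an $\wh\cN^T$-submodule of $\fh$ of codimension one. So there is a $k$-algebra homomorphism $c_\beta\colon\wh\cN^T\to k$ such that
\[
\beta(M\eta)=c_\beta(M)\beta(\eta)\qquad\text{for } M\in\wh\cN^T,\ \eta\in\fh.
\]

Suppose that $c_\beta(M)\ne0$ for some $M\in\wh\cJ^T$. The algebra $\wh R^T[M]$ is finite over the complete local ring $\wh R^T$, so it is a product of local rings. Let $\Pi$ be the idempotent of the factor through which $c_\beta$ factors. It is a multiple of $M$, and hence lies in $\wh\cJ^T$. By the definition of $\Sigma$, the weight $\beta$ is positive on some extremal attracting cocharacter $\chi$. This cocharacter lies in $T_0$, because $\beta$ is a weight of $V$. Then $\beta(\Pi\epsilon)=\beta(\epsilon)\neq0$, contradicting Lemma~\ref{l:key}. Hence $c_\beta$ vanishes on $\wh\cJ^T$.

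Let $\fr\subset\wh\cN$ be the inverse image of the nilradical of the commutative ring $\wh\cN/\wh\cJ$. It is stable under $\fg$, since derivations preserve nilradicals in characteristic zero. We have shown that $\tau(\fr^T\fh)=0$, and we need to show that $\tau(\fr\fg)=0$.

By continuity, it suffices to consider $T$-eigenvectors $M\in\fr$ and $\eta\in\fg$. Since $\tau$ is $T$-invariant, the only remaining case is that of opposite nonzero weights. Choose $\eta'\in\ft$ with $[\eta',\eta]=\eta$. Then
\[
M\eta=(\mathcal L_\eta M)\eta'-[\eta,M\eta'].
\]
The first term lies in $\fr^T\fh$, and the second lies in $[\fg,\fg]$. Both are killed by $\tau$.
\end{proof}

\section{The topological isomorphism problem revisited}

We first treat neighborhoods of constant arcs. We need the following elementary fact.

\begin{lem}\label{l:HS}
Let $\Spec R$ be an affine variety, let $\Theta=\Der_k(R)$, and let $a\colon R\to R[[s,t]]$ be a $k$-algebra homomorphism which is the inclusion modulo $s$. Extend it to an automorphism of $R[[s,t]]$ fixing $s$ and $t$. Then $\partial_ta=a\circ\eta$ on $R$ for some $\eta\in\Theta[[s,t]]$. Moreover, $a(I)\subset I[[s,t]]$ for every $\Theta$-stable ideal $I$.
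\end{lem}

\begin{proof}
We have $a^{-1}\partial_ta=\partial_t+\eta$ and $a^{-1}\partial_sa=\partial_s+\eta'$, with $\eta,\eta'\in\Theta[[s,t]]$. For $f\in I$, the series $\partial_s^na(f)$ agrees modulo $s$ with $(\partial_s+\eta')^nf$, which lies in $I[[s,t]]$.
\end{proof}

\begin{thm}\label{th:local}
Let $x\in X$ and $y\in Y$ be closed points of normal varieties. Let $\Phi\colon\cU\to\cV$ be a homeomorphism between open subsets of $X_\infty$ and $Y_\infty$ such that $\Phi(\iota(x))=\iota(y)$. After replacing $Y$ by a conjugate, the following hold.
\begin{enumerate}
\item The germs $(X,x)$ and $(Y,y)$ have isomorphic minimal formal models.
\item If $(X,x)$ has no smooth factor, for instance if it is an isolated singularity, then $\wh\cO_{X,x}\cong\wh\cO_{Y,y}$.
\end{enumerate}
If $\Phi$ is a weak isomorphism, then no conjugation is needed.
\end{thm}

\begin{proof}
By Theorem~\ref{th:alg}, we may assume that $\Phi$ is a weak isomorphism, with inverse $\Psi$. We may also assume that $X=\Spec R$ and $Y$ are affine. Let $[\lambda]$ denote the map $\gamma(t)\mapsto\gamma(\lambda t)$ on $Y_\infty$, and set
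\[
\phi=\pi\Phi\iota,\qquad \phi'=\pi\Psi\iota,\qquad \rho_\lambda=\Psi[\lambda]\Phi\iota,\qquad h_\lambda=\pi\rho_\lambda .
\]
By normality, $\phi\colon(X,x)\to(Y,y)$ and $\phi'\colon(Y,y)\to(X,x)$ are morphisms of germs, and $\rho$ and $h$ are morphisms on a neighborhood of $\A^1\times\{x\}$. We have
\[
h_\lambda(x)=x,\qquad h_1=\mathrm{id},\qquad h_0=\phi'\phi .
\]
We use the notation of Section~\ref{s:torus}. The endomorphism $\ov h_\lambda$ of $\fm/\fm^2$ induced by $h_\lambda$ is polynomial in $\lambda$, and it lies in $\ov G$ whenever it is invertible. Fix $\lambda\ne0$ for which it is invertible. In the first three steps we show that the derivative of $\delta(\ov h_\lambda)$ vanishes at $\lambda$.

\smallskip
\emph{Step 1: transporting multiplication by $t$.}
Let $X'=\Spec R'$ be a neighborhood of $x$ on which $\rho_\lambda$ is defined and $h_\lambda$ is \'etale. We view $\rho_\lambda$ as a homomorphism $R\to R'[[t]]$. Composing it with the $t$-linear extension of an arc $R'\to A[[t]]$ defines a morphism $\kappa\colon X'_\infty\to X_\infty$ with $\kappa\iota=\rho_\lambda$. The induced maps $R[t]/(t^n)\to R'[t]/(t^n)$ are \'etale, so $\kappa$ is the base change of $h_\lambda$ by $\pi$. The open set $\cU'=\kappa^{-1}(\cU)$ contains $\iota(X')$.

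Let $w$ be a wedge on $X'$ over a test ring, with special arc in $\cU'$. Since $\kappa$ is \'etale, there is a unique wedge $\Lambda w$ with the same special arc such that
\[
(\Phi\kappa\Lambda w)(s,t)=(\Phi\kappa w)(st,t).
\]

Wedges on $X'_{\rm reg}$ are locally parametrized by charts. By Lemma~\ref{l:weak}(1), the coefficients of $\Lambda w$ in \'etale coordinates are regular functions of such a wedge $w$. Moreover, $\Lambda$ commutes with the rescaling of $s$. By homogeneity, we obtain
\[
\partial_s(\Lambda w)|_{s=0}=M_\gamma(\partial_sw|_{s=0}),
\]
where $M_\gamma$ is a linear operator on $\gamma^*\Theta_{X'}$ that depends regularly on the special arc $\gamma$. Along the constant arcs, it acts on $\Theta_{X'}[[t]]$ by a matrix $M=(M_{ij})_{i,j\ge0}$ of endomorphisms of $\Theta_{X'}$. Each row of $M$ has finitely many nonzero entries.

\smallskip
\emph{Step 2: every $M_{0j}$ lies in $\cN$ and is nilpotent modulo $\cJ$.}
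Here $\cN$ and $\cJ$ are those of $X'$. For an arbitrary arc $\gamma$, the wedge $\gamma(st^j)$ has a constant special arc. Its image under $\Lambda$ is natural in $\gamma$, and has first order term $\sum_it^iM_{ij}\dot\gamma$. By Lemma~\ref{l:flow}, all the $M_{ij}$ lie in $\cN$.

For $j\ge1$, consider the wedge $\gamma(s+zt^j)$, where $z$ is a formal parameter. Its first order term in $s$ is $\dot\gamma+zt^j\ddot\gamma+O(z^2)$. Apply $\Lambda$ and set $t=0$. The coefficient of $sz$ in the result is $M_{0j}\ddot\gamma$ plus a quadratic expression in $\dot\gamma$. By Lemma~\ref{l:flow} again, $M_{0j}\in\cJ$.

On an open chart of $\cV$, the map $\pi\Psi$ is a morphism, so it factors through $\psi_{n-1}$ for some $n$. The operation $\Lambda^n$ corresponds to the substitution $s\mapsto st^n$, which makes the $(n-1)$-jet of a wedge independent of $s$. Hence $(\Lambda^nw)(s,0)$ is constant if the special arc of $w$ is general. So the row of index zero of $M_\gamma^n$ vanishes for general $\gamma$, and therefore for every $\gamma\in\cU'$ on $X'_{\rm reg}$. It follows that
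\[
0=(M^n)_{00}\equiv M_{00}^n\pmod\cJ .
\]

\smallskip
\emph{Step 3: the derivative of $h_\lambda$.}
Let $\omega=[\lambda]\Phi\iota\in Y_\infty(R')$. Let $w$ be the wedge with special arc $\iota$ such that $\Phi\kappa w=\omega(t+s)$. Its first order term is $\sum t^j\eta_j$, with $\eta_j\in\Der_k(R')$. Each $\eta_j$ vanishes at $x$, because $\omega$ specializes there to a constant arc.

We have $\Phi\kappa\Lambda w=\omega((1+s)t)$, so $\kappa\Lambda w=\rho_{(1+s)\lambda}$. Setting $t=0$ gives
\[
h_{(1+s)\lambda}=h_\lambda\circ(\Lambda w)(s,0).
\]
The derivative of $h_\lambda^{-1}h_{(1+s)\lambda}$ at $s=0$ is therefore $\sum_jM_{0j}\eta_j$. By Step~2 and Proposition~\ref{p:tau}, this vector field is killed by $\tau$. Since $h_1=\mathrm{id}$, we conclude that $\delta(\ov h_\lambda)=1$ identically.

\smallskip
\emph{Step 4: conclusion.}
View $\ov h_\lambda$ as a point of $\ov G$ over the field of Puiseux series in $\lambda$. Its semisimple part is conjugate to a point of $T$, and the valuation of that point is a rational cocharacter $\nu$. The weights of $\nu$ are the valuations of the eigenvalues of $\ov h_\lambda$, so a positive multiple of $\nu$ is attracting. By Step~3 we have $\langle\delta,\nu\rangle=0$. By Lemma~\ref{l:delta}, $\nu$ acts trivially on $V$, and so $\ov h_0$ is invertible on $V$. In other words, $\phi'\phi$ induces an automorphism of $T_xX/\Theta_X(x)$. By symmetry, $\phi\phi'$ induces an automorphism of $T_yY/\Theta_Y(y)$.

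For a vector field $\eta$ on $X$, the derivative of $\pi\Phi e^{s\eta}\Psi\iota$ at $s=0$ is a vector field near $y$, and its value at $y$ is $d\phi(\eta(x))$. So $d\phi$ maps $\Theta_X(x)$ into $\Theta_Y(y)$, and similarly for $\phi'$. Hence both maps induce isomorphisms between the two quotient spaces.

Let $X_0$ and $Y_0$ be the formal spectra of the minimal formal models. The composite $X_0\to\wh X\to\wh Y\to Y_0$ is injective on tangent spaces, so it is a closed immersion. There is also a closed immersion $Y_0\to X_0$. A surjective endomorphism of a Noetherian ring is bijective, so $X_0\cong Y_0$. This proves (1).

Suppose that $(X,x)$ has no smooth factor, and let $\eta$ be a vector field on $Y$. By Lemma~\ref{l:HS}, the wedge $\Psi e^{s\eta}\Phi\iota$ is constant at $x$. Applying $\Phi$, we see that $e^{s\eta}$ fixes $y$. Thus $(Y,y)$ has no smooth factor, and (2) follows from (1).
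\end{proof}

We can now solve Problem~\ref{pr:top} for normal varieties.

\begin{thm}\label{th:global}
Let $X$ and $Y$ be normal varieties, and let $\Phi\colon X_\infty\to Y_\infty$ be a homeomorphism. After replacing $Y$ by a conjugate, the following hold.
\begin{enumerate}
\item The same minimal formal models occur at the closed points of $X$ and of $Y$.
\item The relation $\Phi(\iota(x))=\iota(y)$ defines a bijection between the closed points with no smooth factor on $X$ and those on $Y$. Corresponding points have isomorphic completed local rings.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\Phi$ is a weak isomorphism, and we keep the notation $\Psi$, $\phi$, $\rho_\lambda$. Call a closed subset of $X$ \emph{invariant} if its ideal is stable under $\Theta_X$.

Let $p\in X$ be a closed point, and let $X^\perp$ be a transversal slice whose completion at $p$ is the minimal formal model. By Artin approximation \cite[Corollary 2.6]{Art69}, $(X,p)$ and $(X^\perp\times\A^m,(p,0))$ have a common \'etale neighborhood. Take the inverse image of $\{p\}\times\A^m$ in this neighborhood, and let $W_p$ be the closure of its image in $X$. Then $W_p$ is invariant, and the points with the same minimal formal model as $p$ are dense in it.

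Let $W$ be a minimal nonempty invariant subset of $W_p$. In characteristic zero, derivations preserve the radical and the minimal primes of a stable ideal. They also preserve the Fitting ideals of a module on which they act. By minimality, $W$ is therefore smooth, and the image $\cF$ of $\Theta_X$ in $\Theta_W$ is a subbundle.

Fix a closed point $x_1\in W$. The arcs in $W$ that are tangent to $\cF$ form a closed subset of $X_\infty$. By Lemma~\ref{l:HS}, this subset contains $\rho_{1+s}(x_1)$ for a formal parameter $s$. So it contains $\rho_\lambda(x_1)$ for all $\lambda$. In particular, it contains
\[
\gamma:=\rho_0(x_1)=\Psi(\iota(y)),\qquad\text{where } y=\phi(x_1).
\]

Let $U$ be an affine neighborhood of $x=\gamma(0)$. We can write $\dot\gamma(t)=\sum c_i(t)\eta_i(\gamma(t))$, where the $\eta_i$ are vector fields on $U$ and $c_i\in k[[t]]$. As in \cite{GK00}, we consider the flow of the time-dependent vector field $\sum c_i(t)\eta_i$. It is an automorphism of $\cO(U)[[t]]$, and it induces an automorphism of $U_\infty$ taking $\iota(x)$ to $\gamma$. We compose $\Phi$ with this automorphism and apply Theorem~\ref{th:local}. It shows that $(X,x)$ and $(Y,y)$ have the same minimal formal model.

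By Artin approximation, suitable products of these germs with affine spaces have a common \'etale neighborhood. So the minimal formal model of every closed point near $x$ occurs on $Y$. Since $x\in W_p$, these include the model of $p$. By symmetry, this proves (1).

If $(X,x)$ has no smooth factor, then we can take $W=\{x\}$. In this case $\gamma=\iota(x)$, and (2) follows from Theorem~\ref{th:local}(2) and symmetry.
\end{proof}

For projective varieties, the examples of \cite{IW10} have no counterpart.

\begin{cor}
Normal projective varieties with homeomorphic arc spaces are isomorphic up to conjugation.
\end{cor}

\begin{proof}
By Theorem~\ref{th:alg}, we have morphisms $\phi$ and $\phi'$ and an algebraic family $h_\lambda\colon X\to X$ joining the identity to $\phi'\phi$. The pull-back of an ample divisor by $\phi'\phi$ is thus numerically equivalent to that divisor. So $\phi'\phi$ is finite of degree one, and hence is an automorphism. The same holds for $\phi\phi'$.
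\end{proof}

Our proof uses the constant arcs at points near $x$. It does not apply to the fiber $\pi^{-1}(x)$ taken on its own, and it leaves the following question open.

\begin{problem}
Which normal singularities $(X,x)$ are determined by the topological space of arcs centered at $x$?
\end{problem}

\end{document}
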